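\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\sG}{\mathscr G}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ba}{\mathbf a}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Real Apollonian Gaskets]{On the Local-Global Principle for Real Apollonian Gaskets}
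\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if an Apollonian gasket is not a dilate of an integral one, then for every $h>0$, almost every positive real number lies within $h$ of a curvature. No Diophantine condition is imposed. Together with the theorem of Bourgain and Kontorovich on integral gaskets, this gives a density one local-global theorem for every Apollonian gasket.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Local-Global Problem over the Reals}\

Fix an Apollonian gasket $\sG$, and write $\sB\subset\R$ for its set of curvatures. Call $\sG$ {\it rational} if $\sB\subset\lambda\Z$ for some $\lambda>0$, and {\it irrational} otherwise. Up to similarity, gaskets form a two-parameter family, of which only countably many are rational. The familiar gasket built on three unit circles is irrational, since it contains the curvature $3+2\sqrt3$.

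A bounded gasket has about $N^{\delta}$ circles of curvature at most $N$, where $\delta=1.30\ldots$ \cite{Boyd2,KO}. A unit interval near $N$ thus receives $N^{\delta-1}$ curvatures on average, and $\sB$ should fill up all the room that local obstructions leave for it. For a primitive integral gasket, that room is a union of residue classes modulo $24$, the admissible integers. For an irrational gasket, the conjectures of Oppenheim and of Davenport--Lewis on quadratic forms suggest that it is the whole line.

\begin{conj}\label{conj}
Let $\sG$ be irrational and $h>0$. Then every sufficiently large real number lies within $h$ of $\sB$.
\end{conj}

Our main result establishes this outside a set of density zero.

\begin{thm}\label{thm:main}
Let $\sG$ be any irrational Apollonian gasket. For every $h>0$,
$$
\meas\{t\in[0,N]:\dist(t,\sB)>h\}=o(N),\qquad N\to\infty.
$$
The same holds if only the circles in one curvilinear triangle of $\sG$ are used.
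\end{thm}

Combining this with \cite{BK} gives a statement about all gaskets.

\begin{cor}\label{cor}
Every Apollonian gasket satisfies exactly one of the following.
\begin{enumerate}
\item After a dilation, its curvatures are coprime integers, and they include almost every admissible positive integer.
\item For every $h>0$, almost every positive real number lies within $h$ of a curvature. In this case $\#(\sB\cap[0,N])/N\to\infty$.
\end{enumerate}
In particular, a gasket is a dilate of an integral one if and only if it has $O(N)$ distinct curvatures in $[0,N]$.
\end{cor}

The last assertion in (2) holds because $\gg N/h$ intervals of length $2h$ are needed to cover half of $[0,N]$.

\begin{rmk}\label{rmk:baire}
No rate for $h$ is possible in this generality. Let $h(N)\to0$. For a rational gasket, the $h(N)$-neighborhood of $\sB$ covers $o(N)$ of $[0,N]$. Rational gaskets are dense among the bounded ones, and for fixed $N$ the measure covered varies continuously. By Baire's theorem, a generic gasket has the same property along a sequence of $N$.
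\end{rmk}

Earlier work on the problem concerns the rational case. Graham, Lagarias, Mallows, Wilks and Yan \cite{GLMWY} posed the local-global conjecture for integral gaskets. Sarnak \cite{Sar} found shifted binary quadratic forms among the curvatures. Using these, Bourgain and Fuchs \cite{BF} proved positive density, and Bourgain and Kontorovich \cite{BK} proved density one, with a power saving. Their theorem has been carried over to other integral packings in \cite{FSZ,RS}. Haag, Kertzer, Rickards and Stange \cite{HKRS} showed that reciprocity laws can exclude infinitely many admissible squares, and proposed a corrected conjecture. We prove neither their conjecture nor Conjecture \ref{conj}. We know of no previous result of the type of Theorem \ref{thm:main}.

For real quadratic forms, the Oppenheim conjecture is a theorem of Margulis \cite{Mar}, and the Davenport--Lewis conjecture is a theorem of G\"otze \cite{Got}. Asymptotic forms of the former are due to Dani and Margulis \cite{DM} and to Eskin, Margulis and Mozes \cite{EMM1,EMM2}; see also \cite{MM,KiO}. In signature $(2,2)$, which is the case arising here, the asymptotic formula needs a Diophantine hypothesis and is false without one.

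\subsection{Methods}\

The curvatures of the circles tangent to a given circle are values of a shifted binary quadratic form. We combine many such forms and estimate a variance. This is done in two ways, according to the scale $N$.

If the gasket is not close to a rational one of small height at scale $N$, we use a large fixed set of forms. Their correlations are controlled by Ratner's theorem and the estimates of \cite{EMM1,EMM2}, apart from the contribution of certain ``quasinull'' planes. Adapting the analysis of \cite[\S10]{EMM2}, we show that these planes matter only if the gasket is within $N^{-1+\sigma}$ of a rational one of height $N^{\sigma}$, where $\sigma$ is small.

At the remaining scales no fixed set of forms can succeed in general. Indeed an integral binary form represents a set of density zero, and the argument of Remark \ref{rmk:baire} applies. Here we pass to a small triangle, inside which the curvatures up to $N$ agree to within $o(1)$ with those of a dilated integral gasket. We then need a density theorem which is uniform in this gasket. We prove one by the circle method, following the minor arc analysis of \cite{BK}. The spectral gap is not used.

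\subsection{Plan for the Paper}\

We describe the forms in \S\ref{sec:pre1}. In \S\ref{sec:setup} we reduce Theorem \ref{thm:main} to one statement for each kind of scale. The results quoted from homogeneous dynamics are in \S\ref{sec:pre2}, and \S\ref{sec:lem} contains counting and local lemmata. The irrational scales are treated in \S\ref{sec:irr}, and the rational scales in \S\S\ref{sec:rat1}--\ref{sec:rat2}.

\subsection{Notation}\

We write $e(x)=e^{2\pi ix}$ and $e_q(x)=e(x/q)$. The number of distinct primes dividing $q$ is $\omega(q)$, and their product is $\rad q$. A starred sum runs over reduced residues. The sup norm of a coefficient vector $p$ is $|p|$. A quadratic form is identified with its symmetric matrix. An integral binary form is primitive if its values have no common factor. A bound involving $N^{\eps}$ holds for every $\eps>0$.

\section{Preliminaries I: Triangles and Their Quadratic Forms}\label{sec:pre1}

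\subsection{Triangles}\

A {\it triangle} is the bounded interstice between three externally tangent circles, its {\it sides}, of curvatures $a_1,a_2,a_3>0$. We identify it with the positive vector $p=(a_1,a_2,a_3,\kappa)$ satisfying
$$
\fq(p):=\kappa^2-a_1a_2-a_1a_3-a_2a_3=0.
$$
By Descartes' theorem, the inscribed circle has curvature
\begin{equation}\label{eq:desc}
a=a_1+a_2+a_3+2\kappa.
\end{equation}
It cuts $p$ into three triangles $A_1p,A_2p,A_3p$, where $A_i$ replaces $a_i$ by $a$ and adds the other two sides to $\kappa$. The matrices $A_i$ lie in $\mathrm{GL}_4(\Z)$, preserve $\fq$, and have nonnegative entries.

Let $\sC(p)$ be the set of circles obtained by repeating this construction. It is indexed by the words in the $A_i$. Let $\sB(p)$ be the set of curvatures of these circles and of the three sides. Each such curvature is
\begin{equation}\label{eq:lin}
a_C=\ell_C(p),
\end{equation}
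where $\ell_C$ is a linear form with nonnegative integer coefficients which does not depend on $p$.

We call $p$ irrational if it is not a multiple of an integer vector. Every triangle of an irrational gasket is irrational, since all curvatures are integer combinations of those of four mutually tangent circles.

We will need one fact about $\delta$. By Boyd \cite{Boyd1,Boyd2}, for all large $Y$,
\begin{equation}\label{eq:boyd}
\#\{C:\ell_C(1,1,1,\sqrt3)\le Y\}\ge Y^{5/4}.
\end{equation}

\subsection{Tangent Circles}\

Let $C\in\sC(p)$ be inscribed in the triangle $(a_1,a_2,a_3,\kappa)$, with curvature $a$. For $x\in\Z^2$, set
$$
f_C(x)=(a+a_1)x_1^2+2(a_1+a_2+\kappa)x_1x_2+(a+a_2)x_2^2.
$$
This form has determinant $a^2$ and trace at most $3a$. Hence
\begin{equation}\label{eq:size}
\tfrac13a(x_1^2+x_2^2)\le f_C(x)\le3a(x_1^2+x_2^2).
\end{equation}

\begin{lem}[\cite{Sar}; see also {\cite[\S3]{HKRS}}]\label{lem:sarnak}
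The circles tangent to $C$ correspond bijectively to the pairs $\pm x$ of primitive vectors in $\Z^2$, and have curvatures $f_C(x)-a$.
\end{lem}

The proof uses only the linear relation $a+a'=2(a_1+a_2+a_3)$ between the two circles tangent to three given ones, so it is valid for real curvatures. Three of the circles tangent to $C$ are the sides of the triangle in which it is inscribed. All the others are inscribed later and have curvature greater than $a$. In particular, $f_C(x)-a\in\sB(p)$ for primitive $x$.

\begin{lem}\label{lem:int}
Let the triangle $p$ be a primitive integer vector whose three sides have distinct curvatures. Then the forms $f_C$, $C\in\sC(p)$, have integer matrices, are primitive, and are pairwise inequivalent.
\end{lem}

\begin{proof}
Write $f_C=Ax_1^2+2Bx_1x_2+A'x_2^2$, so that $AA'=B^2+a^2$. A prime dividing $A$, $2B$ and $A'$ divides $B$ and $a$; for the prime $2$, reduce modulo $4$. It then divides $a_1,a_2,\kappa,a_3$, which is impossible.

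The class of $f_C$ determines $a$. Through the three values below $2a$ at primitive vectors, it also determines the set $\{a_1,a_2,a_3\}$. So it suffices to see that distinct subtriangles have distinct sets of side curvatures. The largest side increases at each step, so no proper subtriangle has the same set as $p$. For a proper subtriangle, the set of its parent is recovered by replacing the largest side by $a_1+a_2+a_3-2\kappa$. Every subtriangle has distinct sides, so its three children have distinct sets. The claim follows by induction.
\end{proof}

\subsection{Rational Approximation}\

We say that a real vector $\xi$ is {\it $(N,s)$-rational} if there are an integer vector $\xi_*\ne0$ and a real number $\lambda$ with
$$
|\xi_*|\le N^{s},\qquad|\xi-\lambda\xi_*|\le N^{-1+s}.
$$
We apply this both to triangles and to the three matrix entries of a binary form.

\begin{lem}\label{lem:three}
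Fix $s>0$ and distinct circles $C_1,C_2,C_3\in\sC(p)$. If $N$ is large and the three forms $f_{C_i}$ are $(N,s)$-rational, then $p$ is $(N,5s)$-rational.
\end{lem}

\begin{proof}
First we show that the linear forms $\ell_{C_i}$ are independent. A relation among them would hold for the oriented curvatures in every M\"obius image of the gasket. Send to infinity a point of $C_1$ which lies on neither $C_2$ nor $C_3$. The first curvature becomes zero and the other two become positive. So the coefficients of $C_2$ and $C_3$ have opposite signs or both vanish. The same holds for each pair, and hence all three vanish.

Write $f_{C_i}=F_i(p)$, with $F_i:\R^4\to\R^3$ an integral linear map. In the coordinates of the triangle in which $C_i$ is inscribed, the kernel of $F_i$ is spanned by $(-1,-1,-1,2)$. This vector is dual under $\fq$ to the linear form \eqref{eq:desc}. Thus each $F_i$ is onto, and the three kernels are independent lines.

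Let $P_i$ be the integer vector approximating $f_{C_i}$. Consider the linear map
$$
\Phi(y)=\big(F_i(y)\times P_i\big)_{i=1,2,3}.
$$
It has integer entries $O(N^s)$, and $|\Phi(p)|\ll N^{-1+2s}$. Its kernel is the intersection of the planes $F_i^{-1}(\R P_i)$. These planes cannot all coincide, since they contain three independent lines. So $\Phi$ has three independent rows. Their $3\times3$ minors give an integer vector $p_*\neq0$, of size $O(N^{3s})$, spanning the common kernel of these rows. Cramer's rule gives $\dist(p,\R p_*)\ll N^{-1+4s}$.
\end{proof}

\section{Setup and Outline of the Proof}\label{sec:setup}

\subsection{The Two Kinds of Scale}\

For a triangle $p$, define
$$
E_p(N,h):=\meas\{t\in[0,N]:\dist(t,\sB(p))>h\}.
$$
We must show that $E_p(N,h)=o(N)$ for irrational $p$. This will follow from the next two theorems.

\begin{thm}\label{thm:rat}
There is an absolute constant $0<\sigma<1/10$ with the following property. Let $p$ be irrational and $h>0$. Then $E_p(N,h)=o(N)$ as $N\to\infty$ through values for which $p$ is $(N,\sigma)$-rational.
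\end{thm}

\begin{thm}\label{thm:irr}
For every $\eta>0$ there is a number $L(\eta)$ with the following property. Let $h>0$ and $0<s<1$. Let $\cF\subset\sC(p)$ be a finite set of circles whose curvatures differ pairwise by at least $h$, and suppose that
$$
h\sum_{C\in\cF}\frac1{a_C}\ge L(\eta).
$$
Then $E_p(N,h)\le\eta N$ for all large $N$ such that no $f_C$ with $C\in\cF$ is $(N,s)$-rational.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorems \ref{thm:rat} and \ref{thm:irr}]
Put $s=\sigma/5$. Call $N$ a rational scale if $p$ is $(N,\sigma)$-rational, and an irrational scale otherwise.

We first produce many well-separated curvatures. Take any three circles in $\sC(p)$, and choose $h_1$ with $h_1/a_C\ge L(1/2)$ for each. At a large irrational scale, Lemma \ref{lem:three} allows us to apply Theorem \ref{thm:irr} with $\cF$ consisting of one of the three. At a rational scale we apply Theorem \ref{thm:rat}. Thus $E_p(N,h_1)\le N/2$ for all large $N$. A maximal $1$-separated subset of $\sB(p)$ therefore has $\gg N$ elements up to $N$, and the sum of their reciprocals diverges.

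Now let $0<h\le1$ and $\eta>0$. Choose a finite set of circles in $\sC(p)$ with $1$-separated curvatures $a_C\ge1$ and
$$
\sum\frac1{a_C}\ge\frac{L(\eta)}h+2.
$$
At a large irrational scale, at most two of their forms are $(N,s)$-rational, by Lemma \ref{lem:three}. Delete those circles. Only finitely many sets $\cF$ arise in this way, so Theorem \ref{thm:irr} gives $E_p(N,h)\le\eta N$ at all large irrational scales. Theorem \ref{thm:rat} gives the same at all large rational scales.
\end{proof}

\subsection{Reduction to a Variance}\

For a circle $C$ of curvature $a$ and an integer $d\ge1$, put
$$
g=d^2f_C,\qquad b=d^2a=\sqrt{\det g},
$$
and define a measure on $\R$ by
\begin{equation}\label{eq:mu}
\mu_{C,d}:=\frac b{\pi N}\sum_{x\in\Z^2}e^{-g(x)/N}\,\delta_{g(x)-a}.
\end{equation}
Let $C$ be drawn from a finitely supported probability distribution on $\sC(p)$. The representation function and its expected value are
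$$
\cR_d(t):=\frac1h\,\E\,\mu_{C,d}\big([t,t+h)\big),\qquad
\cM(t):=\frac1Ne^{-t/N}\one_{t\ge0},
$$
and the normalized variance is
$$
V_d:=N\int_\R|\cR_d(t)-\cM(t)|^2\,dt.
$$
The parameter $d$ serves to remove imprimitive vectors.

\begin{lem}\label{lem:var}
For every integer $D\ge1$ we have, with an absolute implied constant,
$$
E_p(N,h)\ll N\Big(\sum_{d\le D}V_d+\frac1D\Big).
$$
\end{lem}

\begin{proof}
Let $t\in[0,N]$ have $\dist(t,\sB(p))>h$. By Lemma \ref{lem:sarnak}, every vector counted by $\cR_1(t)$ is nonzero and imprimitive. Hence $\cR_1(t)\le\sum_{d\ge2}d^{-2}\cR_d(t)$. Since $\sum_{d\ge2}d^{-2}<2/3$, we get
$$
\frac1{3eN}\le\frac{\cM(t)}3\le\sum_{d\le D}\frac{|\cR_d(t)-\cM(t)|}{d^2}+\sum_{d>D}\frac{\cR_d(t)}{d^2}.
$$
By \eqref{eq:size}, the terms $x\ne0$ in \eqref{eq:mu} have total mass $O(1)$. So $\int_0^\infty\cR_d\ll1$ for all $d$. Apply Chebyshev's inequality to the first sum and Markov's inequality to the second.
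\end{proof}

\section{Preliminaries II: The Space of Lattices}\label{sec:pre2}

\subsection{Equidistribution}\

Fix real positive definite binary forms $g,g'$, with determinants $b^2,b'^2$. For $v=(x,x')\in\R^4$, put
$$
Q(v)=g(x)-g'(x'),\qquad\|v\|^2=g(x)+g'(x').
$$
Lengths and volumes refer to this norm, so $\Lambda=\Z^4$ has covolume $bb'$. In this section and in \S\ref{sec:quasi}, implied constants may depend on $g$ and $g'$.

Choose orthonormal coordinates $(z,z')\in\mathbb C^2$ with $Q=|z|^2-|z'|^2$. Let $K=\mathrm{SO}(2)\times\mathrm{SO}(2)$ rotate $z$ and $z'$, and give $K$ its Haar probability measure. With $u_\pm=(\Re z\pm\Re z')/\sqrt2$ we have
$$
Q=2u_+u_-+(\Im z)^2-(\Im z')^2.
$$
Let $\ba_t$ multiply $u_+$ by $e^{-t}$ and $u_-$ by $e^t$, fixing the other two coordinates. The following is a consequence of Ratner's theorems \cite{Rat}.

\begin{thm}[\cite{Shah}, {\cite[\S4]{EMM1}}]\label{thm:equi}
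Suppose that $Q$ is not a multiple of an integral form. Then for every bounded continuous function $F$ on the space of lattices of covolume $bb'$, the average $\int_KF(\ba_tk\Lambda)\,dk$ tends to the Haar mean of $F$ as $t\to\infty$.
\end{thm}

\subsection{Quasinull Planes}\

Let $e_1,\dots,e_4$ be the standard basis of $\Lambda$. Define a pairing on $\bigwedge^2\R^4$ by
$$
\alpha\wedge\beta=\langle\alpha,\beta\rangle\,e_1\wedge e_2\wedge e_3\wedge e_4.
$$
It is integral on $\bigwedge^2\Lambda$. The Hodge star of $Q$ is the involution $*$ given by $\langle\alpha,*\beta\rangle=(\bigwedge^2Q)(\alpha,\beta)/(bb')$. In particular,
\begin{equation}\label{eq:star}
\langle e_i\wedge e_3,*(e_j\wedge e_3)\rangle=-\frac{g'_{11}}{bb'}\,g_{ij},\qquad i,j\in\{1,2\}.
\end{equation}
The eigenspaces $W_+,W_-$ of $*$ are three-dimensional. They are orthogonal for both the pairing and the norm. In a suitable orthonormal basis of either one, the pairing is a nonzero multiple of $\xi_0\xi_0'-\xi_1\xi_1'-\xi_2\xi_2'$.

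For a rational plane $L$, let $w=w_++w_-$, with $w_\pm\in W_\pm$, be the wedge of a basis of $L\cap\Lambda$. The {\it height} of $L$ is $\|w\|$. The plane is {\it null}, meaning $Q|_L=0$, exactly when $w_+=0$ or $w_-=0$. As in \cite{EMM2}, we call it {\it quasinull} if $\|w_+\|\|w_-\|<1/2$.

\begin{thm}[{\cite[\S5]{EMM1}, \cite[Theorem 2.6]{EMM2}}]\label{thm:emm}
For all $t>0$ and all sufficiently small $\rho>0$, the following holds outside a set of $k\in K$ of measure $O(\rho^{1.04})$. If $L$ is a rational line, a rational hyperplane, or a rational plane which is not quasinull, then $\ba_tk(L\cap\Lambda)$ has covolume at least $\rho$ in its span.
\end{thm}

This theorem involves no Diophantine hypothesis. The two estimates which it combines are also stated in \cite[\S4]{MM}.

\section{Some Lemmata}\label{sec:lem}

\subsection{Counting Quasinull Planes}\label{sec:quasi}\

We keep the notation of \S\ref{sec:pre2}. For a rational plane put
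$$
\epsilon_L:=\min(\|w_+\|,\|w_-\|)/\|w\|.
$$
A quasinull plane of height $\asymp U$ has $\epsilon_L\ll U^{-2}$. We also have
\begin{equation}\label{eq:QL}
\epsilon_L\ll\|Q|_L\|.
\end{equation}
Indeed, if $\|Q|_L\|$ is small, then $L$ is a graph $z'=Az$ with $\|1-A^tA\|\ll\|Q|_L\|$. So $A$ is within $O(\|Q|_L\|)$ of an orthogonal matrix, whose graph is null.

By symmetry we consider only planes with $\|w_-\|\le\|w_+\|$. Let $\mathcal L(U)$ be the set of such quasinull planes with height in $[U,2U)$, and let $U$ be large. Since $\langle w,w\rangle=0$ and $\|w_-\|\ll1/U$, the vector $w_+$ is within $O(U^{-3})$ of the null cone of $W_+$. After a choice of sign,
\begin{equation}\label{eq:angle}
w_+=r\,(1,\cos\vartheta,\sin\vartheta)+O(U^{-3}),\qquad r\asymp U.
\end{equation}
We call $\vartheta$ the angle of $L$.

\begin{lem}\label{lem:angle}
An arc of length $1/U$ contains the angles of $O(1)$ planes of $\mathcal L(U)$. In particular $\#\mathcal L(U)\ll U$. If two planes have angles at distance $\Delta\ge1/U$, then $0<|\langle w,w'\rangle|\ll U^2\Delta^2$.
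\end{lem}

\begin{proof}
By \eqref{eq:angle}, for a constant $c_0\ne0$,
$$
\langle w,w'\rangle=c_0rr'(1-\cos\Delta)+O(U^{-2}).
$$
This gives the last claim. If $U\Delta$ is below a small constant, then the integer on the left vanishes, and so $\Delta\ll U^{-2}$. Hence the vectors $w$ with angles in such a short arc have directions in a cap of radius $O(U^{-2})$. Distinct directions of lattice vectors of length at most $2U$ are $\gg U^{-2}$ apart, which gives the first claim.
\end{proof}

The next lemma improves the bound $O(U)$ for planes which are almost null at scale $N$.

\begin{lem}\label{lem:few}
Fix $0<s<1$ and $R\ge1$, and put $c=s/400$. Suppose that $U$ and $N$ are large, that $U\le R^2N$, and that $g$ is not $(N,s)$-rational. Then fewer than $U^{1-c}$ planes in $\mathcal L(U)$ have $\epsilon_L\le N^{-1+s/2}$.
\end{lem}

\begin{proof}
Suppose there are at least $U/M$ such planes, where $M=U^c$. By Lemma \ref{lem:angle}, we may select $\gg U/M$ of them with $1/U$-separated angles. Cut the circle into equal arcs, of length a large constant times $M/U$. Discard the planes in arcs containing fewer than three. Then $\gg U/M$ planes remain, each belonging to a triple $w_1,w_2,w_3$ from a single arc.

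The Gram determinant of such a triple is
\begin{equation}\label{eq:gram}
2\langle w_1,w_2\rangle\langle w_1,w_3\rangle\langle w_2,w_3\rangle.
\end{equation}
By Lemma \ref{lem:angle} it is a nonzero integer of size $O(M^6)$. So the triple spans a rational three-dimensional space $W$.

The determinant of three vectors $(1,\cos\vartheta_i,\sin\vartheta_i)$ is comparable to the product of the three distances between the $\vartheta_i$. Each $w_i$ is within $O(1/U)$ of the main term in \eqref{eq:angle}. Therefore
$$
\|w_1\wedge w_2\wedge w_3\|\ll U^3\Big(\frac MU\Big)^3+U^2\cdot\frac MU\cdot\frac1U+\frac1U\ll M^3.
$$
This wedge is a lattice vector in a space of dimension $20$, so there are $O(M^{60})$ possibilities for $W$.

One such $W$ thus contains $\gg UM^{-61}$ of our vectors. Their angles are $1/U$-separated, so three of them have angles pairwise $\gg M^{-61}$ apart. The corresponding unit vectors span a parallelepiped of volume $\gg M^{-183}$, and each is within $N^{-1+s/2}$ of $W_+$. It follows that
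$$
\dist(W,W_+)\ll\rho:=M^{183}N^{-1+s/2}.
$$

Let $*_W$ be the involution equal to $1$ on $W$ and to $-1$ on its orthogonal complement for the pairing. It depends smoothly on $W$ near $W_+$, so $*_W=*+O(\rho)$. Its matrix in the basis $e_i\wedge e_j$ is rational, with denominators dividing \eqref{eq:gram}. By \eqref{eq:star}, the form $g$ is within $O(\rho)$ of a multiple of a nonzero integer matrix of size $O(M^6)$. Since $M\ll N^{s/400}$, this makes $g$ $(N,s)$-rational, a contradiction.
\end{proof}

Call a plane {\it $X$-short} if it is quasinull and contains two independent vectors of $\Lambda$ of length at most $X$.

\begin{lem}\label{lem:quasi}
Fix $0<s<1$ and $B,R\ge1$, and put $X=R\sqrt N$. Let $N\to\infty$ through values for which $g$ is not $(N,s)$-rational. Then $Q$ has at most four rational null planes. The other $X$-short planes contain in total $o(N)$ points $v\in\Lambda$ with $\|v\|\le X$ and $|Q(v)|\le B$.
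\end{lem}

\begin{proof}
Three rational null planes with $w\in W_+$ would span $W_+$. Then $*$ would be rational, and by \eqref{eq:star} the form $g$ would be a multiple of an integral form. The same applies to $W_-$, so there are at most four.

An $X$-short plane has height at most $X^2$. Split the heights into dyadic ranges $[U,2U)$, and consider two cases.

{\bf Case 1: $\epsilon_L>N^{-1+s/2}$.} Put $X_0=N^{1/2-s/4}$. We have $U\ll\epsilon_L^{-1/2}\le X_0$. So $L\cap\Lambda$ has a fundamental parallelogram of area $\asymp U$ and diameter $O(X_0)$. Diagonalizing $Q|_L$ and using \eqref{eq:QL}, we see that the part of $L$ where $|Q|\le B$ lies within $O(X_0)$ of two lines. Hence $L$ contains $O(XX_0/U)$ of our points. By Lemma \ref{lem:angle}, the total is $O(N^{1-s/4}\log N)$.

{\bf Case 2: $0<\epsilon_L\le N^{-1+s/2}$.} Being $X$-short, $L$ contains $O(X^2/U)$ lattice points of length at most $X$. By Lemma \ref{lem:few}, the planes of height above a large constant $U_0$ contribute $O(NU_0^{-c})$. There are finitely many planes of height below $U_0$, and none is in this case once $N$ is large. Let $U_0\to\infty$.
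\end{proof}

\subsection{Local Estimates}\

In this subsection $f$ is a primitive positive definite binary form with integer matrix and determinant $a^2$. Implied constants do not depend on $f$.

\begin{lem}\label{lem:nc}
Let $x$ be a uniformly random primitive vector in $[1,Z]^2$. For all $n$ and $q$,
$$
\Pr\big(f(x)\equiv n\bmod q\big)\ll q^{-1/8}+Z^{-1}.
$$
If $q\le Z$ is squarefree, this probability is $\ll2^{\omega(q)}/q$.
\end{lem}

\begin{proof}
There are $\gg Z^2$ primitive vectors, so it suffices to bound the number of all solutions. Modulo a prime $l$ there are at most $2l$ solutions, which gives the second claim.

For the first, take a square box of side $B\ge1$ with $720B^8<q$, and translate its corner to the origin. We claim that the solutions in the box lie on a real conic. Otherwise six of them give a nonzero determinant with rows $(1,x_1,x_2,x_1^2,x_1x_2,x_2^2)$, of absolute value less than $q$. But $q$ divides this determinant times each coefficient of $f$, contradicting primitivity. A conic has $O(B)$ integer points in the box. For large $q$, cover $[1,Z]^2$ by boxes with $B\asymp\min(q^{1/8},Z)$.
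\end{proof}

Next let $g=d^2f$ and $(r,q)=1$. For $\xi\in\Z^2$ define
$$
G_f(r,\xi;q):=q^{-2}\sum_{y\bmod q}e_q\big(rg(y)+\xi\cdot y\big).
$$
The matrix of $f$ has elementary divisors $1$ and $a^2$. Squaring out, we get
\begin{equation}\label{eq:gauss}
|G_f(r,\xi;q)|^2\le q^{-2}\#\{y\bmod q:2gy\equiv0\}\ll_d\frac{(a^2,q)}{q^2}.
\end{equation}

\begin{lem}\label{lem:kl}
Let $f'$ be a second such form, of determinant $a'^2$, with $a\ne a'$ and $a,a'\le T$. Write $q=q_1q_2$, where $q_1$ is the largest divisor of $q$ coprime to $2daa'$. Then
$$
\sideset{}{^*}\sum_{r\bmod q}G_f(r,\xi;q)\overline{G_{f'}(r,\xi';q)}\,e_q\big(r(a'-a)\big)\ll_{d,\eps}T^3q_1^{-3/2+\eps}q_2^{-1}.
$$
\end{lem}

\begin{proof}
By the Chinese remainder theorem, the sum is a product of sums of the same shape modulo $q_1$ and $q_2$, with $\xi,\xi'$ multiplied by units. The factor modulo $q_2$ is $O_d(T^2/q_2)$ by \eqref{eq:gauss}. Modulo $q_1$, completing the square gives
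$$
G_f(r,\xi;q_1)=\Big(\frac{-1}{q_1}\Big)\frac1{q_1}\,e_{q_1}\big(-\overline{4r}\,g^{-1}(\xi)\big).
$$
So that factor is $q_1^{-2}$ times a Kloosterman sum. The latter is $\ll q_1^{1/2+\eps}(a-a',q_1)^{1/2}$ by Weil's bound \cite[Corollary 11.12]{IK}.
\end{proof}

The last lemma is taken from \cite[\S5.2]{BK}; we include the short proof.

\begin{lem}\label{lem:rep}
The total number of representations of an integer $m\ge1$ by inequivalent forms $f$ of determinant $a^2$ is $\ll m^\eps(m,a^2)^{1/2}$. For each $f$ and each $l\mid a^2$, the proportion of $x\bmod l$ with $l\mid f(x)$ is at most $l^{-1/2}$.
\end{lem}

\begin{proof}
Up to automorphs, a primitive representation of $m$ is determined by a solution of $B^2\equiv-a^2\bmod m$. There are $\ll2^{\omega(m)}(m,a^2)^{1/2}$ solutions. Summing over the square divisors of $m$ gives the first claim.

For the second, change variables so that the leading coefficient $A$ of $f$ is coprime to $a$. Then $Af(x)=(Ax_1+Bx_2)^2+a^2x_2^2$. So $l\mid f(x)$ forces $l_1\mid Ax_1+Bx_2$, where $l_1\ge l^{1/2}$ is the least integer with $l\mid l_1^2$.
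\end{proof}

\section{Irrational Scales}\label{sec:irr}

We return to the notation of \S\ref{sec:pre2}. A circle on a sum indicates that points on rational null planes are omitted.

\begin{prop}\label{prop:pair}
Let $\phi\ge0$ be continuous with compact support, and let $0<s<1$. As $N\to\infty$ through values for which $g$ is not $(N,s)$-rational,
\begin{equation}\label{eq:pair}
\frac{bb'}{\pi^2N}\sideset{}{^\circ}\sum_{v\in\Lambda}e^{-\|v\|^2/N}\phi(Q(v))\le\frac12\int_\R\phi+o(1).
\end{equation}
\end{prop}

\begin{proof}
We first prove \eqref{eq:pair} with the Gaussian replaced by the indicator of $\|v\|^2\le N$. The passage to lattices is that of \cite[\S3]{EMM1}.

Let $\Upsilon:\R\to[0,1]$ be continuous, equal to $1$ on $[1/2,1]$, and supported in $[1/4,2]$. Let $\chi\ge0$ be a continuous function of compact support on $\R^2$, with integral $2\pi^2$. Set
$$
\psi(v)=u_+^2\,\Upsilon(u_+)\,\phi(Q(v))\,\chi(\Im z,\Im z').
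$$
This function is supported in a ball whose radius $R\ge1$ does not depend on $\Upsilon$. Integrating first in $u_-$ gives
$$
\int_{\R^4}\psi=\pi^2\int_\R\phi\cdot\int_\R u\Upsilon(u)\,du.
$$

If $\psi(\ba_tkv)\ne0$, then both complex coordinates of $kv$ have argument $O(e^{-t})$ and modulus $\|v\|/\sqrt2+o(1)$, and $u_+(kv)=\|v\|+o(1)$. Using their imaginary parts as coordinates on $K$, we find that
\begin{equation}\label{eq:Kav}
e^{2t}\int_K\psi(\ba_tkv)\,dk=(1+o(1))\,\phi(Q(v))
\end{equation}
as $t\to\infty$, uniformly for $e^t/2\le\|v\|\le e^t$.

For $X\ge Re^t$, let $\Lambda_X$ be the set of points of $\Lambda$ lying on no $X$-short plane, and put
$$
\Sigma(k)=\sum_{v\in\Lambda_X}\psi(\ba_tkv).
$$
Let $L$ be the span of those $v\in\Lambda$ with $\|\ba_tkv\|\le R$. If $L$ is a quasinull plane, then it is $X$-short, and $\Sigma(k)=0$. In every other case, $\Sigma(k)$ is at most a constant divided by the covolume of $\ba_tk(L\cap\Lambda)$. By Theorem \ref{thm:emm}, for large $M$ the set where $\Sigma>M$ has measure $O(M^{-1.04})$. Hence
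$$
\int_K\Sigma(k)\,dk\le\int_K\min\Big(M,\sum_{v\in\Lambda}\psi(\ba_tkv)\Big)dk+O(M^{-0.04}).
$$
Our hypothesis implies that $g$, and so $Q$, is not a multiple of an integral form. Theorem \ref{thm:equi} and Siegel's mean value formula now give
$$
\int_K\Sigma(k)\,dk\le\frac1{bb'}\int_{\R^4}\psi+o(1)
$$
as $t\to\infty$, uniformly in $X\ge Re^t$. Insert \eqref{eq:Kav}, and let $\Upsilon$ decrease to the indicator of $[1/2,1]$. We obtain
$$
\sum_{\substack{v\in\Lambda_X\\e^t/2<\|v\|\le e^t}}\phi(Q(v))\le\Big(\frac{3\pi^2}{8bb'}\int\phi+o(1)\Big)e^{2t}.
$$
Take $X=R\sqrt N$ and sum over $e^t=2^{-j}\sqrt N$, $j\ge0$. The points outside $\Lambda_X$ are handled by Lemma \ref{lem:quasi}. Thus
\begin{equation}\label{eq:ball}
\mathcal N(N):=\sideset{}{^\circ}\sum_{\|v\|^2\le N}\phi(Q(v))\le\Big(\frac{\pi^2}{2bb'}\int\phi+o(1)\Big)N.
\end{equation}

The sum in \eqref{eq:pair} equals $\int_0^\infty e^{-u}\mathcal N(uN)\,du$. For $1/\log N\le u\le\log^2N$, the form $g$ is not $(uN,s/2)$-rational, so \eqref{eq:ball} applies at $uN$. Smaller $u$ contribute $o(N)$ by monotonicity. Larger $u$ contribute $o(N)$ by the trivial bound $\mathcal N(uN)\ll(uN)^2$.
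\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irr}]
Put $\Sigma=\sum_{C\in\cF}1/a_C$, and choose $C\in\cF$ with probability $1/(a_C\Sigma)$. Fix $d$ and write $\cR_C(t)=h^{-1}\mu_{C,d}([t,t+h))$.

For $C,C'\in\cF$, with curvatures $a,a'$, take $g=d^2f_C$ and $g'=d^2f_{C'}$. The form $g$ is not $(N,s)$-rational, and
$$
N\int\cR_C\cR_{C'}=\frac{bb'}{\pi^2N}\sum_{v\in\Lambda}e^{-\|v\|^2/N}\phi(Q(v)),
$$
where
$$
\phi(u)=h^{-2}\max(0,h-|u-a+a'|),\qquad\int\phi=1.
$$

If $C\ne C'$, then $\phi(0)=0$ and the null planes contribute nothing. If $C=C'$, each of the at most four null planes contains at most one point $(x,x')$ for each $x$. Together they contribute at most
$$
\frac{4b^2}{\pi^2Nh}\sum_xe^{-2g(x)/N}=\frac{2b}{\pi h}+o(1).
$$
So Proposition \ref{prop:pair} gives
$$
N\int\cR_C\cR_{C'}\le\frac12+\one_{C=C'}\frac{d^2a}h+o(1).
$$
We also have $N\int\cM^2=1/2$ and, by Riemann summation, $N\int\cR_C\cM\to1/2$. Expanding the square yields
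$$
V_d\le\frac{d^2}{h\Sigma}+o(1).
$$
In Lemma \ref{lem:var}, choose first $D$ and then $L(\eta)$ large in terms of $\eta$.
\end{proof}

\section{Rational Scales I: Integral Triangles}\label{sec:rat1}

The next theorem is coarser than the main theorem of \cite{BK}, but it is uniform in the triangle.

\begin{thm}\label{thm:unif}
For every $\eta>0$ there are $H$ and $N_0$ with the following property. Let $N\ge N_0$, and let $p$ be a primitive integral triangle with distinct sides and $|p|\le N^{1/1000}$. Then $E_p(N,H)\le\eta N$.
\end{thm}

In this section all estimates are uniform in $p$. Implied constants may depend on $d$ and $\eps$.

\subsection{The Family of Circles}\

Put
$$
Z=N^{1/1000},\qquad T=6Z^{11}.
$$
Choose $C_0\in\sC(p)$ uniformly among the circles with $\ell_{C_0}(1,1,1,\sqrt3)\le Z^8$. By \eqref{eq:boyd} there are at least $Z^{10}$ of them, and by \eqref{eq:lin} each has curvature at most $Z^9$. Next choose a primitive $x\in[1,Z]^2$ uniformly. Let $C$ be the circle tangent to $C_0$ which corresponds to $x$. Its curvature is
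$$
a=f_{C_0}(x)-a_{C_0},\qquad a_{C_0}<a\le T.
$$
Thus $C\in\sC(p)$, and $C_0$ is one of the three sides of the triangle in which $C$ is inscribed. Each circle therefore has probability
\begin{equation}\label{eq:atom}
\Pr(C)\ll Z^{-12}\ll\frac1{TZ}.
\end{equation}

For $q\ge1$ define
$$
\mathcal W(q):=\frac{2^{\omega(q)}}q\;\E\big[(a^2,q)\big]\;\max_n\Pr(a\equiv n\bmod q).
$$

\begin{lem}\label{lem:W}
There is an absolute function $\eta_1(J)\to0$, as $J\to\infty$, such that
$$
\sum_{J<q\le\sqrt N}\mathcal W(q)\ll\eta_1(J)+N^\eps Z^{-1/8}.
$$
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:nc} with $C_0$ fixed. Let $q\le Z$. Since
$$
(a^2,q)\le\frac q{\rad q}\,(a,\rad q),
$$
the second part of that lemma gives $\E[(a^2,q)]\ll3^{\omega(q)}q/\rad q$. With the first part, we get
$$
\mathcal W(q)\ll\frac{6^{\omega(q)}}{q^{1/8}\rad q}.
$$
The right side is summable over all $q$, as its Euler product shows. Let $\eta_1(J)$ be the tail of this sum.

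For $q>Z$ the maximum in $\mathcal W(q)$ is $O(Z^{-1/8})$. Moreover $\sum_{q\le\sqrt N}(a^2,q)/q\ll N^\eps$.
\end{proof}

\subsection{Dissection of the Circle}\

The measure $\mu_{C,d}$ is supported on $\Z$. Write
$$
S_C(\theta)=\sum_n\mu_{C,d}(\{n\})\,e(n\theta).
$$
The arcs
\begin{equation}\label{eq:arcs}
\theta=\frac rq+\beta,\qquad q\le\sqrt N,\quad(r,q)=1,\quad|\beta|\le\frac1{q\sqrt N},
\end{equation}
cover $\R/\Z$, and almost every point is covered at most twice. We write $\oint$ for the sum of the integrals over all these arcs.

Put $\zeta=1-2\pi iN\beta$, so that $\int_\R|\zeta|^{-2}d\beta=1/(2N)$. Poisson summation gives
$$
S_C(\theta)=\frac{e(-a\theta)}\zeta\sum_{\xi\in\Z^2}G_{f_C}(r,\xi;q)\exp\Big(-\frac{\pi^2Ng^{-1}(\xi)}{q^2\zeta}\Big).
$$
On each arc, let $S_C^\sharp$ be the term $\xi=0$, and let $S_C^\flat$ be the sum of the other terms.

\begin{lem}\label{lem:sharp}
For each $q$ and $\beta$,
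$$
\sideset{}{^*}\sum_{r\bmod q}\big|\E S_C^\sharp(r/q+\beta)\big|^2\ll|\zeta|^{-2}\,\mathcal W(q).
$$
\end{lem}

\begin{proof}
Split the units modulo $q$ into their $O(2^{\omega(q)})$ square classes. On one class, $\gamma_C=e(-a\beta)G_{f_C}(r,0;q)$ does not depend on $r$. Keeping $\gamma_C$ fixed, extend the sum to all residues $r$. With $C'$ an independent copy of $C$,
\begin{align*}
\sum_{r\bmod q}\big|\E[\gamma_Ce_q(-ar)]\big|^2
&=q\,\E\big[\gamma_C\overline{\gamma_{C'}}\,\one_{a\equiv a'\bmod q}\big]\\
&\le q\,\E|\gamma_C|^2\,\max_n\Pr(a\equiv n\bmod q).
\end{align*}
Now use \eqref{eq:gauss}.
\end{proof}

\begin{lem}\label{lem:flat}
We have $\oint|\E S_C^\flat|^2=o(1/N)$.
\end{lem}

\begin{proof}
Write
\begin{equation}\label{eq:split}
|\E S_C^\flat|^2=\E\big[S_C^\flat\overline{S_{C'}^\flat}\,\one_{a\ne a'}\big]+\sum_n\big|\E[S_C^\flat\one_{a=n}]\big|^2.
\end{equation}

{\bf Case 1: $a\ne a'$.} Let
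$$
\rho=\Re\frac N{q^2\zeta}=\frac N{q^2|\zeta|^2}.
$$
By \eqref{eq:arcs} we have $\rho\gg1$. By \eqref{eq:size}, the absolute values of the exponentials with $\xi\ne0$ sum to $O(T/\rho)$. These exponentials do not depend on $r$, so Lemma \ref{lem:kl} gives
$$
\sideset{}{^*}\sum_{r\bmod q}S_C^\flat\overline{S_{C'}^\flat}
\ll\frac{N^\eps T^5}{|\zeta|^2\rho^2\,q_1^{3/2}q_2}
\ll\frac{N^\eps T^5q^2}{N\,q_1^{3/2}q_2}.
$$
Integrating in $\beta$ gives $O(N^{-3/2+\eps}T^5q_1^{-1/2})$. There are $O(N^\eps)$ possible values of $q_2$, and $q_1\le\sqrt N$. So the first term of \eqref{eq:split} contributes
$$
\ll N^{-5/4+\eps}T^5=o(1/N).
$$

{\bf Case 2: $a=a'$.} Here we write $S_C^\flat=S_C-S_C^\sharp$. Lemma \ref{lem:nc}, applied with a very large modulus, gives $\Pr(a=n)\ll1/Z$. By Cauchy--Schwarz and \eqref{eq:gauss},
$$
\oint\sum_n\big|\E[S_C^\sharp\one_{a=n}]\big|^2\ll\frac1{NZ}\sum_{q\le\sqrt N}\frac{\E[(a^2,q)]}q\ll\frac{N^\eps}{NZ}.
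$$
By Parseval's identity, the corresponding expression for $S_C$ is at most $2\sum_n\sum_{m\ge0}\nu_n(m)^2$, where
$$
\nu_n(m)=\frac{d^2n}{\pi N}\,e^{-d^2m/N}\;\E\big[\one_{a=n}\,\#\{x:f_C(x)=m\}\big].
$$
The terms $m=0$ contribute $O(T^2/N^2)$. For $m\ge1$, we combine \eqref{eq:atom} with Lemmas \ref{lem:int} and \ref{lem:rep} to get
$$
\nu_n(m)\ll\frac{N^\eps}{NZ}\,(m,n^2)^{1/2}.
$$
Apply this to one factor of $\nu_n(m)^2$. The terms $m\ge1$ are then
$$
\ll\frac{N^\eps}{NZ}\;\E\bigg[\sum_{l\mid a^2}l^{1/2}\,\frac aN\sum_{\substack{x\in\Z^2\\l\mid f_C(x)}}e^{-g(x)/N}\bigg].
$$
Since $al^2\le T^5\le N$, each residue class of $x$ modulo $l$ contributes $O(N/(al^2))$ to the inner sum. By Lemma \ref{lem:rep}, at most $l^{3/2}$ classes occur. So the expectation is $O(N^\eps)$, and this case also contributes $o(1/N)$.
\end{proof}

\subsection{The Variance}\

\begin{proof}[Proof of Theorem \ref{thm:unif}]
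Fix a large integer $J$, and take $h=H=J!$. The function $\cR_d$ is constant between consecutive integers. Replacing $\cM(t)$ by $\cM(\lceil t\rceil)$ and applying Parseval's identity, we get
$$
V_d\ll N\int_0^1\big|\Theta(\theta)\,\E S_C(\theta)-\widehat\cM(\theta)\big|^2d\theta+o(1),
$$
where
$$
\Theta(\theta)=\frac1H\sum_{0\le j<H}e(-j\theta),\qquad
\widehat\cM(\theta)=\frac1{N(1-e^{-1/N}e(\theta))}.
$$
Since $|\Theta|\le1$, Lemma \ref{lem:flat} allows us to replace $S_C$ by $S_C^\sharp$ on each arc. Outside the arc with $q=1$, the integral of $|\widehat\cM|^2$ is $O(N^{-3/2})$. Three ranges of $q$ remain.

For $q=1$ we have $\widehat\cM=1/\zeta+O(1/N)$ and
$$
\Theta\,\E S_C^\sharp=\frac{1+O((T+H)|\beta|)}\zeta.
$$
The difference is $O((T+H)/N)$, which contributes $o(1)$ to $V_d$.

For $2\le q\le J$ we have $\Theta(r/q)=0$. So $|\Theta\,\E S_C^\sharp|\ll H|\beta/\zeta|\ll H/N$, and the contribution is again $o(1)$.

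For $q>J$ we use Lemmas \ref{lem:sharp} and \ref{lem:W}. Altogether,
$$
V_d\ll_d\eta_1(J)+o(1).
$$
In Lemma \ref{lem:var}, choose $D$, then $J$, and then $N_0$ sufficiently large.
\end{proof}

\section{Rational Scales II: Passage to a Small Triangle}\label{sec:rat2}

If $p$ is $(N,\sigma)$-rational, then its curvatures of size $N$ may differ from those of the rational approximation by $N^\sigma$. This is too much to apply Theorem \ref{thm:unif} directly. We remove the loss with Birkhoff's contraction principle for positive matrices \cite{Bir}.

\begin{proof}[Proof of Theorem \ref{thm:rat}]
Implied constants may now depend on $p$. Suppose that
$$
|p-\lambda p_*|\le N^{-1+\sigma},\qquad|p_*|\le N^\sigma.
$$
We may take $p_*$ primitive and $\lambda>0$. For large $N$, the entries of $p_*$ are positive and $\lambda\asymp1/|p_*|$. The integer $\fq(p_*)$ is $O(N^{-1+3\sigma})$, so it vanishes. Thus $p_*$ is an integral triangle. Since $p$ is irrational, $|p_*|\to\infty$ as $N\to\infty$, and therefore
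\begin{equation}\label{eq:lam}
\lambda\to0.
\end{equation}

The matrix $P=A_3A_2A_1$ has positive entries, and it maps every triangle to one with distinct sides. For positive vectors $u,v$, let $I(u,v)$ be the smallest interval containing the four ratios $u_j/v_j$. Each ratio $(Pu)_i/(Pv)_i$ is the average of these ratios with weights $P_{ij}v_j/(Pv)_i$. If $v_j$ is the largest entry of $v$, then its weight is at least $c_1=1/(4\max_{i,j}P_{ij})$ for every $i$. Hence $I(Pu,Pv)$ is contained in $I(u,v)$, and its length is at most $1-c_1$ times that of $I(u,v)$.

The interval $I(p,p_*)$ lies within $O(\lambda N^{-1+\sigma})$ of $\lambda$. Let $m$ be the least integer with $(1-c_1)^m\le N^{-2\sigma}$. Then there is a $\lambda'\sim\lambda$ such that $I(P^mp,P^mp_*)$ lies within $O(\lambda'N^{-1-\sigma})$ of $\lambda'$. The forms in \eqref{eq:lin} have nonnegative coefficients. So for every $n\in\sB(P^mp_*)$, the set $\sB(P^mp)\subset\sB(p)$ contains a number
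\begin{equation}\label{eq:close}
\lambda'n\big(1+O(N^{-1-\sigma})\big).
\end{equation}

We have $|P^mp_*|\ll N^{c_2\sigma}$ for an absolute constant $c_2\ge1$. Fix $\sigma$ with $c_2\sigma<1/1000$. Given $\eta>0$, Theorem \ref{thm:unif} then applies to the primitive triangle $P^mp_*$ at the scale $N/\lambda'\ge N$. It shows that outside a set of measure $\eta N$, each $t\in[0,N]$ satisfies $|t-\lambda'n|\le\lambda'H$ for some $n\in\sB(P^mp_*)$. Here $H$ depends only on $\eta$. For these $t$, \eqref{eq:close} gives
$$
\dist(t,\sB(p))\le\lambda'H+O(N^{-\sigma}).
$$
By \eqref{eq:lam}, this is less than $h$ once $N$ is large.
\end{proof}

Theorems \ref{thm:rat} and \ref{thm:irr} are now both established, and with them Theorem \ref{thm:main}.

\end{document}
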